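\documentclass[aps,a4paper,12pt]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Tr}{\mathrm{Tr}\,}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cX}{\mathcal X}
\newcommand{\st}[1]{\medskip\noindent{\bf #1.}}
\newcommand{\pf}{\medskip\noindent\emph{Proof.} }
\newcommand{\qed}{\hfill$\square$\medskip}

\begin{document}

\title{Fine structure of the peak hierarchy in sparse random ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study the limiting eigenvalue distribution of sparse Bernoulli matrices with mean degree $c$, keeping all clusters and not only the linear chains. Remove the highest peak from a spectral window of width $\eps$. We prove that, away from the origin, the largest mass that can remain is $\exp[-\Theta(\sqrt{\ln(1/\eps)})]$. This holds for every $c\neq1$ outside a countable subset of $(1,e)$; for $c$ in that subset finitely many energies are excluded. Above the percolation threshold the same function is the modulus of continuity of the continuous part, which is not H\"older continuous on any interval. We also prove that the Lifshitz tails of the chain ensemble are replaced by power-law bounds. In particular, at the percolation threshold the mass just below $\lambda=2$ lies between two powers of $\eps$.
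\end{abstract}

\maketitle

\section{Introduction}

\subsection{Some facts about the peaks of sparse spectra}

The spectrum of a sparse random graph contains a dense set of peaks. Avetisov, Krapivsky and Nechaev \cite{akn} described their hierarchy at the percolation point by retaining the linear chains, which make up about 95\% of the clusters. The chain peaks sit at $2\cos(\pi p/k)$, have heights of order $e^{-k}$, and are ordered by the Farey construction. At distance $\eps$ from the edge $\lambda=2$ their envelope has the Lifshitz form $e^{-\pi/\sqrt\eps}$. The relation of this picture to the Dedekind $\eta$-function, conjectured in \cite{akn}, was examined further in \cite{np}.

For the full ensemble the known results are mostly qualitative. The peaks are located exactly at the eigenvalues of finite trees, which are the totally real algebraic integers \cite{salez1,salez2}. A continuous part exists if and only if $c>1$ \cite{bsv}. An absolutely continuous part was found for large $c$ in \cite{ab}, and recently, with almost everywhere positive density, for all $c>1$ \cite{bcs}. The origin has its own transition at $c=e$ \cite{bls,cs}. For uniform random trees, Golinelli \cite{gol} observed holes around the peaks numerically and expected an irregular density.

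The quantitative bounds known to us are logarithmic. Determinant arguments \cite{luck} bound the mass of a punctured $\eps$-neighborhood of an algebraic energy by $O(1/\ln(1/\eps))$. Bounds of the same order hold on lattices \cite{craig} and on other unimodular graphs with suitable geometry \cite{bord}.

\subsection{The hierarchy beyond linear chains}

In this work we determine how closely the peaks of the full ensemble can crowd together. Chain peaks of height at least $e^{-L}$ are at least of order $L^{-2}$ apart in the bulk. With branching allowed, the least distance becomes $e^{-\Theta(L^2)}$. The continuous part concentrates on exactly the same scale.

Several ingredients come from earlier work. Our trees combine a caterpillar construction in the spirit of Shearer \cite{shearer} with Mignotte's mechanism for producing close roots \cite{mig}, which was applied to nonsymmetric integer matrices in \cite{alps}. The classification of vertices is a finite version of the decomposition of Salez \cite{salez2}, and extends leaf removal \cite{ks} to nonzero energies. The use of a truncated Riesz energy for stationary measures is due to Gorodetski, Kleptsyn and Monakov \cite{gkm}. The Green function of the infinite cluster is treated as a stationary measure of random M\"obius maps in \cite{bcs}, at almost every energy, where a moment bound comes from averaging. We need \emph{every} energy, including the resonant ones, so that moment bound has to be proved.

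Section II defines the model and states the results. Section III constructs the close peaks. Section IV classifies subtrees at a fixed energy, and Section V controls those that the classification leaves undecided. The proofs are completed in Section VI, and the remaining questions are collected in the Discussion.

\section{The model}

Let $A$ be the adjacency matrix of the Erd\H{o}s--R\'enyi graph with $N$ vertices and edge probability $c/N$. As $N\to\infty$, the graph converges locally to the Galton--Watson tree $T$ with root $o$ and Poisson$(c)$ offspring. We use the following standard facts \cite{bl,bls}. The adjacency operator of $T$ is almost surely essentially self-adjoint. The mean eigenvalue distribution converges weakly to $\mu=\E\mu_o$, where $\mu_o$ is the spectral measure of $T$ at the root. For nonreal $z$, the diagonal resolvent entry at a uniform vertex converges in law, jointly with the neighborhood of that vertex. Finally, if $T_v$ is the subtree of descendants of $v$, then $g_v=\langle\delta_v,(z-A_{T_v})^{-1}\delta_v\rangle$ satisfies
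\be
g_v=\frac1{z-\sum_{w\ {\rm child\ of}\ v}g_w}.
\label{cavity}
\ee

Let $J$ be a compact interval of positive length with $0\notin J$, and let $\mu_{\rm cont}$ be the nonatomic part of $\mu$. Taking suprema over intervals $I\subset J$ of length $\eps$, define
\be
\omega(\eps)=\sup_I\Big[\mu(I)-\max_{x\in I}\mu(\{x\})\Big],\qquad
\omega_{\rm cont}(\eps)=\sup_I\mu_{\rm cont}(I)\le\omega(\eps).
\ee
In Section IV we define a \emph{finite} set $\cX_c$ of exceptional energies. It is empty for $c\le1$, for $c\ge e$, and for all but countably many other $c$.

\st{Theorem 1} \emph{There are $C,\delta>0$, depending on $c$ and $J$, such that for all small $\eps$:}

(a) \emph{for every $c>0$ we have $\omega(\eps)\ge e^{-C\sqrt{\ln(1/\eps)}}$;}

(b) \emph{for every $c>1$ we have $\omega_{\rm cont}(\eps)\ge e^{-C\sqrt{\ln(1/\eps)}}$;}

(c) \emph{if $c\ne1$ and $J\cap\cX_c=\emptyset$, then $\omega(\eps)\le e^{-\delta\sqrt{\ln(1/\eps)}}$.}

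\st{Theorem 2} \emph{Let $c>0$.}

(a) \emph{Every interval $I\subset J$ of small length $\eps$ contains a peak of height at least $\eps^{C}$, where $C=C(c,J)$.}

(b) \emph{If $\lambda\notin\cX_c\cup\{0\}$ is an eigenvalue of a finite tree, then $\mu(\{x:0<|x-\lambda|<\eps\})\le\eps^{\delta}$ for small $\eps$, where $\delta=\delta(c,\lambda)>0$.}

\medskip
The letters $C$ and $\delta$ denote positive constants whose values may change. The $\ell^2$ norm is written $\|\cdot\|_2$.

\section{Satellites of a peak}

Since $\mu$ is symmetric, we take $J\subset(0,\infty)$ in this section. A given rooted tree with $n$ vertices and bounded degrees occurs as $T$ with probability at least $e^{-Cn}$. Rooting it where an eigenvector is largest shows that each of its eigenvalues carries a peak of height at least $e^{-Cn}/n$.

\subsection{Trees with a prescribed approximate eigenvalue}

Fix an integer $k$ with $k>E^2+4E$ for all $E\in J$. At energy $E$, a pendant leaf contributes $1/E$ to the sum in \eqref{cavity}. A pendant star with $k$ leaves contributes $-E/(k-E^2)\in(-\frac14,0)$. Hence, for any $|t|\le E+4$, boundedly many leaves and stars give a total $\sigma$ with $t-\sigma\in[\frac14,\frac12]$: add leaves until $\sigma\ge t$, and then add stars.

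Decorate the vertices of a path $v_0,\dots,v_n$ in turn so that their totals $\sigma_l$ satisfy
$$
q_l:=E-1/q_{l-1}-\sigma_l\in[\tfrac14,\tfrac12],\qquad 1/q_{-1}:=0 .
$$
Call this tree $\Gamma_n(E)$. Put $\psi(v_l)=q_0\cdots q_{l-1}$, with $\psi(v_0)=1$, and extend $\psi$ to the decorations by the eigenvalue equation. This equation then fails only at $v_n$. We obtain
\be
\|(E-A)\psi\|_2\le2^{1-n}\|\psi\|_2,
\label{quasi}
\ee
and this remains true if $v_n$ is joined by one edge to any other tree. The tree has $O(n)$ vertices and bounded degrees, so taking $n=\lceil\log_2(8/\eps)\rceil$ proves Theorem 2(a).

\subsection{Resonant combs}

By Theorem 2(a) there is a tree eigenvalue $\lambda$ in the interior of $J$. Fix a rooted finite tree $S_\lambda$ with an eigenvector for $\lambda$ that does not vanish at the root. Its root Green function obeys $|g(x)|\ge\delta/|x-\lambda|$ near $\lambda$.

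Let $m$ be large and $\rho=2^{-m}$. Continue the path of $\Gamma_{m+2}(\lambda+2\rho)$ by vertices $u_1,\dots,u_m$, and attach a copy of $S_\lambda$ to each $u_i$. The resulting tree $\Gamma$ has $O(m)$ vertices and bounded degrees. By \eqref{quasi} it has an eigenvalue $E'$ with $\frac32\rho\le E'-\lambda\le\frac52\rho$. Let $\phi$ be a unit eigenvector for $E'$.

No decoration (leaf, star or $S_\lambda$) has an eigenvalue in $(\lambda,\lambda+3\rho)$. Thus $\phi$ is determined by its values on the backbone $v_0,\dots,u_m$, where it solves a three-term recursion. In particular $\phi(u_m)\ne0$. On the comb the recursion is
$$
(E'-g(E'))\,\phi(u_i)=\phi(u_{i-1})+\phi(u_{i+1}),\qquad \phi(u_{m+1})=0,
$$
with $|E'-g(E')|\ge\delta/\rho$. Induction from the free end gives $|\phi(u_i)|\le C\rho\,|\phi(u_{i-1})|$. Therefore
\be
0<|\phi(u_m)|\le(C\rho)^{m-1}\le2^{-m^2/2}.
\label{comb}
\ee

Attach one more leaf to $u_m$. By \eqref{comb} the new tree has an eigenvalue $E''$ within $2^{-m^2/2}$ of $E'$. Moreover $E''\ne E'$. Indeed, at energy $E'$ only the last equation of the recursion has changed, and $\phi(u_m)\ne0$. We have found two distinct peaks of height at least $e^{-Cm}$ at distance at most $2^{-m^2/2}$. This proves Theorem 1(a).

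\section{Resonant subtrees at a fixed energy}

\subsection{General formalism: Witnesses}

Fix a real $E\ne0$. Assign values $a(v)\in\mathbb R\cup\{\infty\}$ by finitely many applications of two rules.
\begin{itemize}
\item[(i)] If all children $w$ of $v$ have finite values, then $a(v)=1/(E-\sum_wa(w))$, with $1/0=\infty$. This includes the case of no children.
\item[(ii)] If some child of $v$ has value $\infty$, then $a(v)=0$.
\end{itemize}
A derivation of $a(v)$ is a finite subtree, called a \emph{witness}. It keeps all children when (i) is used and one child when (ii) is used. Let $W(v)$ be the least size of a witness. We call $v$ a \emph{pole} if $a(v)=\infty$, a \emph{cut} if $a(v)=0$, \emph{regular} if it has any other value, and \emph{free} if it has no witness.

For $\beta\ge1$ and an integer $L$, consider the gap condition
\be
\text{no tree with $n\le L$ vertices has an eigenvalue $x$ with }0<|x-E|<e^{-\beta n}.
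\label{gap}
\ee

\st{Lemma 1} \emph{Assume \eqref{gap}, let $z=E+i\eta$, and let $v$ have a witness with $n\le L$ vertices. If $a(v)$ is finite, there is a vector $f_v$ supported on the witness such that}
$$
(E-A_{T_v})f_v=\delta_v,\quad f_v(v)=a(v),\quad\|f_v\|_2\le e^{\beta n},\quad|g_v-a(v)|\le\eta e^{2\beta n}.
$$
\emph{If $v$ is a pole, then $\psi_v=\delta_v+\sum_wf_w$ (sum over children) is in the kernel of $E-A_{T_v}$, and $|{\rm Im}\,g_v|\ge e^{-4\beta n}/\eta$.}

\pf In case (i) we have $(E-A_{T_v})(\delta_v+\sum f_w)=(E-\sum a(w))\delta_v$, which defines $f_v$ or $\psi_v$. In case (ii) put $f_v=-\psi_w$ for the retained child $w$.

If $a(v)$ is finite, $E-A$ is invertible on the witness. Indeed, a kernel vector is orthogonal to $\delta_v=(E-A)f_v$, so it vanishes at $v$. In case (ii) the equation at $v$ makes it vanish at $w$ too. By induction it vanishes on the remaining branches. Thus \eqref{gap} gives $\|f_v\|_2\le e^{\beta n}$.

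Let $\mu_f$ be the spectral measure of $f_v$. Then $g_v-a(v)=-i\eta\int\frac{E-x}{z-x}\,d\mu_f(x)$, whose modulus is at most $\eta\|f_v\|_2^2$. For a pole, $1/g_v=i\eta+\sum_w(a(w)-g_w)$ has modulus at most $\eta e^{2\beta n}$ and imaginary part at least $\eta$. \qed

Any fixed witness satisfies these bounds for some $\beta$. Hence $a(v)=\lim_{\eta\to0}g_v$, and the four types are well defined.

The \emph{cluster} $S$ of a pole $v$ consists of $v$ and the descendants reached through regular vertices only. All branches hanging from $S$ are rooted at cuts. The restriction of $\psi_v$ to $S$ is a nowhere vanishing eigenvector of $A_S$, and $E$ is a simple eigenvalue of $A_S$ by the invertibility just proved. Conversely, suppose a finite subtree has a nowhere vanishing eigenvector for $E$ and all its hanging branches are rooted at cuts. Then each of its vertices, taken as the root, is a pole with that cluster, because the values $a$ are the ratios of the eigenvector along edges.

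\subsection{Distribution of types}

Let $F,Z,R,U$ be $c$ times the probabilities that the root is a pole, a cut, regular or free. The numbers of children of these types are independent Poisson variables with these means. Put $c_*=ce^{-F}$ and $\theta=R+F$. The rules give
\be
Z=c-c_*,\qquad U=c_*-\theta,\qquad\theta=c_*e^{-U},\qquad\text{so}\qquad\theta e^{-\theta}=c_*e^{-c_*}.
\label{types}
\ee

We claim that $\theta\le1$. Let $F_k,Z_k,R_k$ count only witnesses with at most $k$ levels, and put $\bar F_k=F-F_k$, and so on. Then
$$
\bar R_{k+1}+\bar F_{k+1}=\theta(1-e^{-\bar R_k-\bar Z_k}),\qquad\bar Z_{k+1}=c_*(e^{\bar F_k}-1).
$$
The sum $\bar R_k+\bar F_k+\bar Z_k$ is positive and tends to zero. Since $c_*\ge\theta$, each step multiplies it by at least $\theta-o(1)$. This proves the claim.

Write $\vartheta(y)$ for the solution in $(0,1]$ of $\vartheta e^{-\vartheta}=ye^{-y}$, so that $\theta=\vartheta(c_*)$. One has $y\vartheta(y)<1$ for $y\ne1$. The function $\Psi(y)=\ln y+\vartheta(y)$ is strictly increasing: this is clear for $y\le1$, and $y\Psi'=(1-y\vartheta)/(1-\vartheta)$ for $y>1$. Also
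\be
\Psi(c_*)=\ln c+R .
\label{psi}
\ee

Let $\tau(E)$ be the least size of a tree with eigenvalue $E$, with $\tau=\infty$ if there is none. A smallest such tree has a nowhere vanishing eigenvector, so $F>0$ exactly when $\tau<\infty$. Let $N_n(E)$ count the rooted labelled trees on $n$ vertices whose root is a pole and whose other vertices are regular. Put $\Phi_E(x)=\sum_nN_n(E)x^n/n!$. Summing over the possible clusters gives
\be
F=\Phi_E(ce^{-c_*}),\qquad F_{k+1}\le\Phi_E(ce^{-c+Z_k}).
\label{Phi}
\ee
Here $N_n(E)=0$ for $n<\tau(E)$, and $\sum_EN_n(E)\le n^n\le e^nn!$ by Cayley's formula.

If $c\ne1$, choose $\epsilon>0$ with $x_1=ce^{-c+c\epsilon}<1/e$. We have $Z_k\le cF_{k-1}$. If $\tau(E)$ is large, induction in \eqref{Phi} gives $F_k\le\epsilon$ for all $k$, and then $F\le\Phi_E(x_1)$. Consequently
\be
\sum_{E:\ \tau(E)\ge n}F(E)\longrightarrow0\qquad(n\to\infty,\ c\ne1).
\label{Fsum}
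\ee

Define
$$
\cX_c=\{E\ne0:\ \tau(E)<\infty,\ c_*(E)=1\}.
$$
This set is finite for $c\ne1$ by \eqref{Fsum}. If $E\in\cX_c$, then $\ln c=F\in(0,1)$, because $R>0$; hence $1<c<e$. Moreover $\ln c=\Phi_E(c/e)$. The right side is convex in $c$, so there are at most two solutions for each $E$. This proves the properties of $\cX_c$ stated in Section II.

From now on $\cK$ is a compact set disjoint from $\cX_c\cup\{0\}$. If $c=1$, it consists of a single tree eigenvalue. All constants are uniform in $E\in\cK$. By \eqref{Fsum}, $c_*$ stays away from $1$ on $\cK$. Thus $\theta$ and $\theta c_*$ are at most some $\kappa<1$.

\st{Lemma 2} \emph{There is $s_0>0$ such that $\E[e^{s_0W(o)};\,o\text{ is not free}]\le C$.}

\pf Put $c_K=c\exp[-c\,\Prob(o\text{ is a pole},\,W\le K)]$. By \eqref{Fsum} we can fix $K$ such that $\theta c_K$ stays below a constant less than $1$. Let $X=e^{s\min(W,m)}-1$. Let $\Delta_R,\Delta_F,\Delta_Z$ be $c$ times the expectation of $X$ on the corresponding type. Rule (i) gives
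$$
\Delta_R+\Delta_F\le\theta\,(e^{s+\Delta_R+\Delta_Z}-1).
$$
For a cut, $W$ is one plus the minimum over its pole children. Hence
$$
X\le e^{s(K+1)}-1+e^s\sum_{w\ \rm pole}X_w\,\mathbf 1\{\text{no other pole child has }W\le K\},
$$
and $\Delta_Z\le c(e^{s(K+1)}-1)+e^sc_K\Delta_F$. Put $\Delta=\Delta_R+\Delta_F+\sqrt{\theta/c_K}\,\Delta_Z$, and note that $\theta\ge ce^{-c}$. As long as $s,\Delta\le1$,
$$
\Delta\le\max(\theta,\sqrt{\theta c_K})\,\Delta+C(s+\Delta^2).
$$
Since $\Delta$ is continuous in $s$ and vanishes at $s=0$, we get $\Delta\le Cs$ on an interval independent of $m$. Let $m\to\infty$. \qed

\section{Green function of a free vertex}

In this section and in Section VI\,A we assume \eqref{gap} and put
$$
\eta=e^{-8\beta L},\qquad z=E+i\eta .
$$
It is essential that no constant depends on $\beta$. By Lemma 1, a regular vertex or a cut with $W\le L$ has $|g|\le2e^{\beta W}$. We prove the following bound for free vertices.

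\st{Proposition 1} $\Prob\big(o\text{ is free},\ |g_o|>e^{\beta L}\big)\le Ce^{-\delta L}$.

\medskip
If $c_*<1$ then $U=0$ and there is nothing to prove. So let $c_*>1$; then $U$ is bounded below. Let $\nu$ be the law of $g_o$ given that $o$ is free. By \eqref{cavity}, $\nu$ is the law of
\be
\frac1{z-V-X_1-\dots-X_p}.
\label{rde}
\ee
Here $V$ is the sum over the regular and cut children, the $X_i$ have law $\nu$, and $p$ is Poisson$(U)$ conditioned to be positive. These variables are independent. By \eqref{types},
\be
\Prob(p=1)=\theta,\qquad\E p=c_* .
\label{p}
\ee

\subsection{General formalism: Energy of a measure}

Give the Riemann sphere the chordal metric $d(x,y)=|x-y|/\sqrt{(1+|x|^2)(1+|y|^2)}$. Inversion is an isometry, and translation by $Y$ is bi-Lipschitz with constant $(1+|Y|)^2$. The \emph{step with side term} $Y$ is the map $x\mapsto1/(z-Y-x)$.

For $\alpha,r\in(0,1)$ and a finite positive measure $f$ of mass $|f|$, put
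$$
\|f\|^2=\iint\big(d(x,y)^2+r^2\big)^{-\alpha}f(dx)f(dy).
$$
The kernel is positive and is a mixture of Gaussian kernels in $\mathbb R^3$. So $\|\cdot\|$ is monotone and obeys Minkowski's inequality. The following facts are immediate:
\begin{itemize}
\item $\|f\|\le r^{-\alpha}|f|$, and a ball of radius $r$ has $f$-mass at most $3r^\alpha\|f\|$.
\item The squared norms of the restrictions of $f$ to disjoint sets sum to at most $\|f\|^2$.
\item If a map shrinks distances on the support of $f$ by at most a factor $\Lambda\ge1$, it multiplies $\|f\|$ by at most $\Lambda^\alpha$.
\end{itemize}

The number $\ell$ of children of a vertex that are leaves is Poisson$(ce^{-c})$, and they contribute $\ell/z$ to the side term. This randomness alone produces a contraction.

\st{Lemma 3} \emph{There are $\gamma<1$, $\epsilon_1>0$ and $C$ with the following property. Let $P_i$ be the Markov operators of independent steps with side terms $Y_i+\ell_i/z$, where $\ell_i$ is Poisson$(ce^{-c})$ and independent of everything else. Suppose $\alpha\le\epsilon_1$ and $\E[(1+|Y_i|)^{2\alpha};G_i]\le1+\epsilon_1$ for events $G_i$ of probability at least $1-q$. Then, for all $k$,}
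\be
\|P_k\cdots P_1f\|\le C\gamma^k\|f\|+C(1+qr^{-\alpha})|f| .
\label{LY}
\ee

\pf Fix an integer $k_0$ with $k_0/|z|\ge3$ and put $a=k_0/z$. The law of $(\ell_1,\ell_2)$ dominates $\pi_0>0$ times the uniform law on the pairs $(nk_0,nk_0)$, $n=1,\dots,16$. For such a pair, the two steps are the composition of
$$
x\mapsto z-Y_1-x,\qquad\sigma_n(x)=na+\frac1{x-na},\qquad x\mapsto\frac1{z-Y_2-x}.
$$
The discs $O_n=\{|x-na|\le1\}$ are at mutual chordal distance at least $\delta$, and $\sigma_n$ maps the complement of $O_n$ into $O_n$. Let $\Lambda$ be a common bi-Lipschitz constant of the $\sigma_n$. Then
$$
\sum_n\|\sigma_n(f\mathbf 1_{O_n})\|\le4\Lambda^\alpha\|f\|,\qquad
\Big\|\sum_n\sigma_n(f\mathbf 1_{O_n^c})\Big\|\le4\Lambda^\alpha\|f\|+16\delta^{-\alpha}|f| .
$$
The first bound is Cauchy--Schwarz, and the second uses the separation of the images. So the average of the $\sigma_nf$ has norm at most $\frac12\Lambda^\alpha\|f\|+C|f|$.

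For the remaining part of the law of $(\ell_1,\ell_2)$ use the Lipschitz bound. Off $G_1\cap G_2$ use the trivial bound $r^{-\alpha}|f|$. The coefficient of $\|f\|$ after two steps is then at most $1-\pi_0/2+o(1)$ as $\epsilon_1\to0$. Iteration gives \eqref{LY}. \qed

\subsection{Absence of near-atoms}

Lemma 3 cannot yet be applied to \eqref{rde}, because the side term contains the uncontrolled variables $X_i$. We first obtain a qualitative bound.

\st{Lemma 4} \emph{For every $\epsilon>0$ there is $K$ such that, if $L\ge K$, each ball of radius $e^{-K\beta}$ has $\nu$-mass at most $\epsilon$.}

\pf Suppose not, and take a sequence of counterexamples with $K\to\infty$ and $L\ge K$. We pass to subsequences so that the countably many probabilities below converge. ``Almost always'' means with probability tending to one. A sequence of random variables $X$ is \emph{tame} if $\beta^{-1}\ln^+|X|$ is tight.

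\emph{Choice of scale.} Put $\Sigma=z-1/g_o$. We may assume that $\beta^{-1}\ln^+|g_o|$ and $\beta^{-1}\ln^+|\Sigma|$ converge in law on $[0,\infty]$. Choose $t\to\infty$, with $t\le K$, so slowly that for $M=e^{\beta t}$ both $g_o\mathbf 1\{|g_o|\le M\}$ and $\Sigma\,\mathbf 1\{|\Sigma|\le M^2\}$ are tame.

Call $v$ \emph{large} if $|g_v|>M$. Let $\xi$ be the sum of $g_w$ over the large children of $v$, and call $v$ \emph{open} if $|\xi|\le M$. The sum over the other children is tame. Hence $\xi$ is tame on the event that $v$ is open, and a vertex that is not open is almost always not large.

Use the energy with $r=1/M$ and $\alpha=1/(\beta\sqrt t)$. Then $r^\alpha\to0$, and $(1+|Y|)^{2\alpha}\to1$ in probability for tame $Y$. For fixed $k$ and tame side terms, \eqref{LY} therefore becomes
\be
r^\alpha\|P_k\cdots P_1f\|\le C\gamma^kr^\alpha\|f\|+o(1)|f| .
\label{LY2}
\ee

\emph{Deep vertices.} An open vertex is called $0$-deep. It is $(k+1)$-deep if it has a $k$-deep child that is not large. These events decrease with $k$. Let $\hat f_k$ be $c$ times the law of $g_o$ restricted to the event that $o$ is $k$-deep, and let $f_k$ be its restriction to $|g|\le M$. Put $D_k=|\hat f_k|$, $d_k=|f_k|$ and $\tilde c=D_0$.

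Each $d_k$ is bounded away from zero. Indeed, along a path we can attach one or two leaves to each vertex so as to keep $|g|\le2|z|$.

The large and the non-large children are independent Poisson processes. Select a non-large $k$-deep child uniformly. For $k\ge1$ this gives
\be
D_{k+1}=\tilde c\,(1-e^{-d_k}),\qquad\hat f_{k+1}=w_kP_kf_k,\qquad w_k=D_{k+1}/d_k,
\label{deep}
\ee
where $P_k$ is a step with a tame side term. Leaves are neither large nor $1$-deep, so their number is an independent Poisson variable, as Lemma 3 requires.

\emph{The weights are bounded.} Up to the factor $w_1\cdots w_{k-1}$, the measure $f_k$ is obtained from $f_1$ by applying the steps and deleting the mass in $|x|>M$ after each one.

We have $P_1f_1\ge\pi_mf'$, where $\pi_m>0$ and $f'$ is obtained by making $\ell_1$ uniform on $\{1,\dots,m\}$. For a tame starting point and side term, the $m$ images are at mutual distance $e^{-O(\beta)}$. Minkowski's inequality gives $r^\alpha\|f'\|\le(m^{-1/2}+o(1))|f_1|$. The deleted region lies in a ball of radius $r$. By \eqref{LY2}, the total mass deleted from $f'$ in any fixed number of steps is at most $(Cm^{-1/2}+o(1))|f_1|$.

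Fix $m$ so that this is at most $|f_1|/2$. Since $|f_k|\le c$, we obtain in the limit $w_1\cdots w_{k-1}\le C$ for all $k$. By \eqref{LY2} again, in the limit
\be
\hat f_k(\text{any ball of radius }r)\le C\gamma^k .
\label{ball}
\ee

\emph{Identification of the free vertices.} We now work with the limiting values. By \eqref{ball}, $D_k-d_k\to0$. The common limit $d$ of $D_k$ and $d_k$ solves $d=\tilde c(1-e^{-d})$. If $d=0$, then $w_k\to\tilde c$, and bounded products force $\tilde c\le1$. In both cases $\tilde c-d=\vartheta(\tilde c)$.

By Lemmas 1 and 2, regular vertices and cuts are almost always not large. Poles almost always have $|{\rm Im}\,g|>M$. All imaginary parts have the same sign, so a cut is almost always not open. Hence $\tilde c\le c_*$. Similarly, a regular vertex is almost always open. A vertex with $W\le k$ is eventually not $k$-deep, because a path of open vertices starting there cannot leave its witness.

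Let $\tilde F$ be $c$ times the probability of being large. The large vertices and the regular vertices are asymptotically disjoint. Both kinds are open, and their probability of being $k$-deep vanishes as $k\to\infty$. Thus $\vartheta(\tilde c)\ge\tilde F+R$. A vertex with no large child is open, so $\tilde c\ge ce^{-\tilde F}$. Together with \eqref{psi}, these inequalities give
$$
\Psi(\tilde c)\ge\ln c+R=\Psi(c_*).
$$
Since $\Psi$ is strictly increasing, $\tilde c=c_*$ and $d=U$.

The $k$-deep vertices are therefore free, and exhaust the free vertices, up to an error that vanishes as $k\to\infty$. By \eqref{ball}, the $\nu$-mass of any ball of radius $e^{-K\beta}\le r$ tends to zero. This is a contradiction. \qed

\subsection{Power-law tail}

We now prove Proposition 1. Use the energy with $r=e^{-\beta L}$ and $\alpha=\alpha_0/\beta$. It suffices to show that $b:=\|\nu\|$ is bounded, since $3r^\alpha=3e^{-\alpha_0L}$. We fix, in this order, a large integer $j$, a small $\epsilon$, a constant $K_2$ and a small $\alpha_0\le s_0$. We may then assume that $L$ is large.

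\emph{Splitting the recursion.} Let $\cH=\{x:d(x,\infty)<1/M\}$, where $M\le e^{K_2\beta}$ is chosen below. Put $\nu_\cH=\nu\mathbf 1_\cH$ and $y=\|\nu_\cH\|$.

If no $X_i$ in \eqref{rde} lies in $\cH$, regard $X_1$ as the variable. Otherwise regard the one of largest modulus as the variable. Size-biasing and \eqref{p} give
$$
\nu\le P(\nu\mathbf 1_{\cH^c})+c_*\tilde P\nu_\cH .
$$
Here $P$ has side term $V+\sum_{i=2}^pX_i\mathbf 1\{X_i\notin\cH\}$. The operator $\tilde P$ has side term $V+\sum_{i=1}^{p'}X_i$, where $p'$ is Poisson$(U)$, and it acts only on points with $|x|\ge\max_i|X_i|$. With $Qf=P(f\mathbf 1_{\cH^c})$, iteration yields
\be
\nu\le P^j\nu+c_*\sum_{i=0}^{j-1}Q^i\tilde P\nu_\cH .
\label{iter}
\ee

A step of $P$ shrinks distances by at most $(1+|z|+|V|+pM)^2$. On its domain, a step of $\tilde P$ shrinks them by at most $(2+|z|+|V|+p')^2$. If all children contributing to $V$ have $W\le L$, then $1+|V|\le\prod_w3e^{\beta W(w)}$.

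By Lemma 2, this condition fails with probability at most $Ce^{-s_0L}\le Cr^\alpha$. Its failure therefore contributes only an additive constant to our norms. When it holds in all $j$ steps, the product $\Lambda$ of the $j$ distortion factors is such that $\beta^{-1}\ln\Lambda$ has a uniformly bounded exponential moment. Hence $\E[\Lambda^\alpha;G]\le\Prob(G)+o(1)$ for any subevent $G$, where $o(1)\to0$ as $\alpha_0\to0$. Lemma 3 applies to $P$, and \eqref{iter} gives
\be
b\le C_0\gamma^jb+2cjy+C,\qquad
y\le C_0\gamma^jb+c_*\Big\|\sum_{i<j}\mathbf 1_\cH Q^i\tilde P\nu_\cH\Big\|+C,
\label{by}
\ee
with $C_0$ independent of $j$.

\emph{Returns to $\cH$.} Let $h_0$ be the step of $\tilde P$, and let $h_1,\dots,h_{j-1}$ be the steps of $P$. The sum in \eqref{by} transports each point of $\cH$ to its first return to $\cH$.

Call a realization \emph{moderate} if $|z|+|V|+\sum|X_i|\le e^{K_1\beta}$ in every step, before truncation. By Lemmas 2 and 4 we can fix $K_1\ge2$ so that this has probability at least $1-\epsilon$. We take $M>2e^{K_1\beta}$, so that there is no truncation on this event. All the compositions are then bi-Lipschitz with constant $\Lambda_0=e^{3jK_1\beta}$.

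Put $x_i=h_i\circ\dots\circ h_0(\infty)$, using the untruncated steps. These points do not depend on $M$, and $x_0=0$. In a moderate realization a return at time $i$ requires
\be
d(x_i,\infty)<2\Lambda_0/M .
\label{hit}
\ee
For $M>2\Lambda_0$ this excludes $i=0$. Suppose the step $h_1$ has $p\ge2$, and condition on everything except its variable $X_2$. Then \eqref{hit} confines $X_2$ to a ball of radius $2\Lambda_0^2/M$. By Lemma 4 this has probability at most $\epsilon$ once $M\ge M_0$, for a suitable $M_0=e^{O(\beta)}$. By \eqref{p}, moderate realizations that allow a return have total probability at most $\theta+j\epsilon$.

To avoid counting a realization at several times, consider the shell
$$
\mathcal S=\{x:\ (2\Lambda_0M)^{-1}\le d(x,\infty)<2\Lambda_0/M\}.
$$
The shells for $M=M_0(2\Lambda_0)^{2l}$, $1\le l\le\lceil(j+1)/\epsilon^2\rceil$, are disjoint. This range of $M$ determines $K_2$. For at least one of these values, which we now choose,
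$$
\|\nu\mathbf 1_{\mathcal S}\|\le\epsilon b,\qquad\Prob(\text{some }x_i\in\mathcal S)\le\epsilon .
$$

Take a moderate realization with no $x_i$ in $\mathcal S$. The orbit of any point of $\cH\setminus\mathcal S$ stays within $1/(2M)$ of $(x_i)$. So all these points first return at the same time, namely the first $i$ satisfying \eqref{hit}. Only one term of the sum sees them. The other realizations have probability at most $2\epsilon$. For them, and for the points of $\mathcal S$, we bound the $j$ terms separately. Altogether,
$$
\Big\|\sum_{i<j}\mathbf 1_\cH Q^i\tilde P\nu_\cH\Big\|\le(\theta+3j\epsilon+o(1))\,y+2j\epsilon b+C .
$$

Recall that $c_*\theta\le\kappa<1$. For small $\epsilon$ and $\alpha_0$, the second inequality of \eqref{by} gives
$$
y\le\frac2{1-\kappa}\,(C_0\gamma^j+2cj\epsilon)\,b+C .
$$
Insert this into the first inequality. For $j$ large and then $\epsilon$ small we obtain $b\le b/2+C$. Since $b\le r^{-\alpha}<\infty$, it follows that $b\le C$. \qed

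\section{Tails of the spectral density}

\subsection{Counting eigenvalues near a resonance}

\st{Proposition 2} \emph{If $E\in\cK$ satisfies \eqref{gap}, then}
\be
\mu\big(\{x:\ 0<|x-E|<e^{-8\beta L}\}\big)\le Ce^{-\delta L}.
\label{key}
\ee

\pf We may assume that $L$ is large. Work in the graph with $N$ vertices, and let $N\to\infty$ with $L$ fixed. The notions below involve bounded neighborhoods, which are trees for all but $o(N)$ vertices. We absorb these exceptions in the error terms. All counts are understood in expectation.

Put $H=E-A$, and let $\Pi$ be the spectral projection of $A$ on $(E-\eta,E+\eta)$. A \emph{block} is the cluster $S$ of a vertex which, as the root, is a pole with $W\le L$. The value of $W$ is the same for all roots in $S$, and distinct blocks are disjoint.

Let $B$ be the span of the eigenvectors of the blocks, extended by zero, and let $\Pi_B$ be the projection on $B$. Let $\partial$ be the set of outer neighbors of blocks. Since $H$ maps $B$ into $\ell^2(\partial)$,
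\be
\dim\ker H\ge\dim B-|\partial| .
\label{lower}
\ee
We show that $\Tr\Pi$ hardly exceeds the right side.

Call $v$ \emph{bad} if $\|\Pi(1-\Pi_B)\delta_v\|_2>e^{-3\beta L}$. A vertex $v$ of a block $S$ is not bad. Indeed, by \eqref{gap} we have $(1-\Pi_B)\delta_v=(E-A_S)\chi$ for some $\chi$ supported on $S$ with $\|\chi\|_2\le e^{\beta|S|}$. This differs from $H\chi$ by multiples of the vectors $\delta_u=Hf_u$, where $u$ runs over the cuts hanging from $S$. Thus $(1-\Pi_B)\delta_v=H\chi'$ with $\|\chi'\|_2\le e^{2\beta L}$, and $\|\Pi H\|\le\eta$.

For a vertex outside the blocks, $\Pi_B\delta_v=0$ and $\|\Pi\delta_v\|_2^2\le2\eta|(z-A)^{-1}_{vv}|$. Lemmas 1 and 2 and Proposition 1 show that there are at most $CNe^{-\delta L}$ bad vertices. Hence
\be
\Tr\Pi(1-\Pi_B)=\sum_v\|\Pi(1-\Pi_B)\delta_v\|_2^2\le CNe^{-\delta L}.
\label{outB}
\ee

Each $u\in\partial$, taken as the root, has at least two pole children: one in the adjacent block, and one in the branch that makes $u$ a cut. Call $u$ \emph{good} if it has pole children $w_1,w_2$ with $W\le L/3$, and neither $u$ nor any neighbor is bad. By Lemma 2, and by Cauchy--Schwarz for the degrees, all but $CNe^{-\delta L}$ vertices of $\partial$ are good.

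For good $u$ put $f_u=-\psi_{w_1}$. Then $Hf_u=\delta_u$ and $\|f_u\|_2\le e^{\beta L}$. We claim that $f_u\in B$. Join the witnesses of $w_1$ and $w_2$ at $u$. The resulting tree has at most $L$ vertices and consists of clusters joined by cuts, each cut having two neighbors in it. It is therefore a witness for each vertex of these clusters, so they are all blocks. By the construction in Lemma 1, $f_u$ is a combination of their eigenvectors.

Put $y_u=\Pi_BH\delta_u$. For good $u$ and $u'$ we have $\langle f_{u'},y_u\rangle=\delta_{uu'}$ and
$$
\|\Pi y_u\|_2\le\eta+(|E|+\deg u)\,e^{-3\beta L}.
$$
The $y_u$ are thus linearly independent. Let $\Pi_Y$ be the orthogonal projection on their span, which lies in $B$. The operator $\sum_uy_uf_u^{\,T}$ is the identity on this span, so
$$
\Tr\Pi\Pi_Y\le\sum_u\|\Pi y_u\|_2\|f_u\|_2\le CNe^{-2\beta L}.
$$
Also $\Tr\Pi(\Pi_B-\Pi_Y)\le\dim B-\#\{\text{good }u\}$. Combining these bounds with \eqref{lower} and \eqref{outB} gives
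$$
\Tr\Pi\le\dim\ker H+CNe^{-\delta L}+o(N).
$$
Apply weak convergence to the open interval $(E-\eta,E+\eta)$ and the closed set $\{E\}$. This yields \eqref{key}. \qed

\subsection{Upper bounds}

Let $\lambda\ne\lambda'$ be eigenvalues of trees with $n$ and $n'$ vertices. The product of all nonzero differences between the two spectra is a Galois-invariant algebraic integer, so its modulus is at least one. The mean square eigenvalue of a tree is less than $2$, whence $\prod_i(1+|\lambda_i|)\le(1+\sqrt2)^n$. Bounding each of the other differences by $(1+|\lambda_i|)(1+|\lambda_j'|)$, we obtain the Liouville-type inequality
$$
|\lambda-\lambda'|\ge(1+\sqrt2)^{-2nn'}\ge e^{-2nn'} .
$$
So \eqref{gap} holds at $E=\lambda$ with $\beta=2n$, for every $L$. Proposition 2 with $\cK=\{\lambda\}$ proves Theorem 2(b).

For Theorem 1(c), let $\cK$ be a compact neighborhood of $J$ avoiding $\cX_c\cup\{0\}$. Given $I\subset J$ of length $\eps$, pick $E\in I$, and let $L$ be the largest integer with $\eps<e^{-136L^2}$. There are two cases.
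\begin{itemize}
\item Condition \eqref{gap} holds at $E$ with $\beta=17L$. Then Proposition 2 gives $\mu(I\setminus\{E\})\le Ce^{-\delta L}$.
\item Some tree with $n\le L$ vertices has an eigenvalue $\lambda$ with $|\lambda-E|<e^{-17Ln}$. Then $\lambda\in\cK$ for small $\eps$, and $I$ lies within $e^{-16nL}$ of $\lambda$. Proposition 2 at $\lambda$, with $\beta=2n$, gives $\mu(I\setminus\{\lambda\})\le Ce^{-\delta L}$.
\end{itemize}
Since $L$ is of order $\sqrt{\ln(1/\eps)}$, Theorem 1(c) follows.

\subsection{Concentration of the continuous part}

It remains to prove Theorem 1(b). Let $c>1$, and take $\Gamma,E',\phi$ from Section III\,B. On each decoration, $\|\phi\|_2$ is at most $C/\rho$ times the modulus of $\phi$ at the attachment vertex. So some backbone vertex $o$ has $|\phi(o)|\ge e^{-Cm}$.

Let $G$ be the event that $T$ is the tree $\Gamma$ rooted at $o$, with one extra child $w$ at $u_m$. Then $\Prob(G)\ge e^{-Cm}$, and given $G$ the subtree $T_w$ is an independent copy of $T$.

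Let $I=[E'-s,E'+s]$ with $s=2\cdot2^{-m^2/2}/|\phi(o)|$. For large $m$ we have $s\le2^{-m^2/3}$ and $I\subset(\lambda+\rho,\lambda+3\rho)$. By \eqref{comb}, the spectral component of $\phi$ outside $I$ has norm at most $|\phi(o)|/2$. Therefore
\be
\mu_o(I)\ge|\phi(o)|^2/4\ge e^{-Cm}\qquad\text{on }G.
\label{local}
\ee
We must show that this mass is often not carried by the atoms of $\mu$.

Let $x\in I$ be an atom of $\mu$, hence a tree eigenvalue \cite{salez1,salez2}. The minimum of $\tau$ on $I$ tends to infinity with $m$, so $x\notin\cX_c$ for large $m$. Apply Proposition 1 at $x$, let $L\to\infty$, and use $|g_o|\ge\mu_o(\{x\})/\eta$. Together with Lemma 1, this shows that almost surely $\mu_o(\{x\})>0$ forces $o$ to be a pole at energy $x$.

In that case $w$ is not free. To see this, follow the backbone from $o$ to $w$. A pole or a regular vertex has no free child. A cut has a pole child, and this must be the next vertex on the way to $w$, since $x$ is not an eigenvalue of any decoration.

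The tree $T_w$ is infinite with probability $1-\vartheta(c)/c>0$, and free vertices have infinite subtrees. By \eqref{types}, the probability that $T_w$ is infinite but $w$ is not free at $x$ equals
$$
\frac{[c-\vartheta(c)]-[c_*(x)-\vartheta(c_*(x))]}c\le CF(x).
$$
By \eqref{Fsum}, the sum of these probabilities over $x\in I$ tends to zero. Hence, with conditional probability bounded below, $\mu_o$ charges no atom of $\mu$ in $I$. Then \eqref{local} gives $\mu_{\rm cont}(I)\ge e^{-Cm}$, while $I$ has length at most $2\cdot2^{-m^2/3}$. This completes the proof of Theorem 1. \qed

\section{Discussion}

\subsection{Chains and the full ensemble}

Linear chains dominate the count of clusters, but they do not govern the fine structure of the spectrum. For chains, Farey spacing makes the analogue of $\omega(\eps)$ equal to $\exp[-\Theta(\eps^{-1/2})]$ in the bulk. For the full ensemble we have obtained
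$$
\ln\omega(\eps)\asymp-\sqrt{\ln(1/\eps)} .
$$
The square root reflects a two-level hierarchy. A peak at $\lambda$ has satellites at distance $2^{-m}$. The resonance at $\lambda$ then acts as a barrier that splits each of these satellites on the scale $e^{-\Theta(m^2)}$, at a cost in height of only $e^{-O(m)}$.

The Lifshitz edge of \cite{akn} also disappears. Since $2$ is an eigenvalue of the star with four leaves, Theorem 2 gives
$$
\eps^{C}\le\mu\big((2-\eps,2)\big)\le\eps^{\delta}
$$
for all $c\le1$ and small $\eps$. The chain contribution is of order $e^{-\pi/\sqrt\eps}$ at $c=1$, up to power-law factors, and is negligible in comparison.

For $c>1$, Theorem 1(b) shows that $\mu_{\rm cont}$ is not H\"older continuous on any interval. In particular it cannot have a density in $L^p$, for any $p>1$, on any interval.

\subsection{Remaining questions}

We have not determined the constants in Theorem 1 or the exponents in Theorem 2, and we make no claim at the origin. Our uniform upper bound also leaves out $c=1$ and neighborhoods of the finitely many energies in $\cX_c$. In both cases witnesses become critical, and the uniform exponential bound of Lemma 2 is lost. At $c=1$ we have proved the lower bound of Theorem 1 and the whole of Theorem 2.

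\st{Conjecture} The upper bound of Theorem 1(c) holds for every $c>0$ and every compact interval not containing zero.

\end{document}
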